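\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\jm}{j_{\max}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\red}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\title{Melonic Tensor Quantum Mechanics\\ Beyond Perturbation Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Gurau--Witten model of any odd rank $D\ge3$ and the Klebanov--Tarnopolsky model have the large $N$ free energy of the Sachdev--Ye--Kitaev model for $\beta J\le\pi/\sqrt2$. At every temperature, their thermodynamics is governed by a matrix-valued solution of the melonic Schwinger--Dyson equation. We also give an explicit quartic Hamiltonian, without disorder, which has the Sachdev--Ye--Kitaev free energy at every temperature.
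\end{abstract}

\section*{Introduction}

\subsubsection*{From random tensors to the SYK model}

Melonic graphs lead the $1/N$ expansion of tensor models \cite{Gur10}. In the first instance, this is a statement about each order of a perturbative series. Turning it into a statement about the model requires non-perturbative bounds that are uniform in $N$. The loop vertex expansion provides them for the quartic models with unitary invariance \cite{Gur13,DGR,Del}.

The same graphs govern the Sachdev--Ye--Kitaev (SYK) model of fermions with random couplings \cite{SY,Kit}. Witten \cite{Wit} concluded that a fermionic tensor Hamiltonian should reproduce its large $N$ limit with no disorder. The $1/N$ expansion of this Gurau--Witten model was worked out in \cite{Gur16}. Klebanov and Tarnopolsky \cite{KT} gave a version with a single tensor, based on \cite{CT}. As recalled in the introduction of \cite{Del}, this is how melonic dominance came to interest holography.

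The interactions of these models are simplices, and fall outside the constructive results above. To our knowledge, their free energy had not been shown to converge to the SYK one at any finite temperature. The agreement of all Taylor coefficients does not settle the question, since a phase invisible in perturbation theory could dominate.

\subsubsection*{Recent developments}

For the disordered model, the limiting free energy was obtained at high temperature by Gamarnik, Pernice, Schmidhuber and Zlokapa \cite{GPSZ}, and at every temperature by He \cite{He}. Both works rest on the randomness of the couplings. New melonic models without disorder were proposed in \cite{BLM,Pra}, on the basis of diagrammatic and cavity arguments. For quartic tensor Hamiltonians, bounds on the spectrum are given in \cite{KMPT}. In related two-flavour models, the symmetric solution of the melonic equation is found to be unstable at low temperature \cite{KKTZ}. A general theorem must therefore allow for symmetry breaking.

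We prove such a theorem. It holds at every temperature, for any deterministic Hamiltonian whose coupling tensor obeys three norm conditions (Theorem \ref{thm:general}). Witten's equivalence follows at high temperature (Theorem \ref{thm:GW}). A sum of a slowly growing number of tetrahedral interactions then gives an SYK model without disorder at all temperatures (Theorem \ref{thm:all}).

The main new step is to couple many copies of the system weakly, so that all polynomials of bounded degree have small fluctuations. This plays the role of the pinning lemmas of classical probability \cite{Mon}. Its proof uses reflection positivity and Gaussian domination \cite{FSS,DLS}, with the signs that fermions require \cite{Lieb}. We also borrow the idea of bounding an odd operator by its anticommutator \cite{KMPT,HO}, and the characterisation of equilibrium by energy--entropy inequalities \cite{Sew}.

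\subsubsection*{Plan of the paper}

Section \ref{sec:models} defines the models and states the results. Section \ref{sec:pin} constructs the states with small fluctuations. Section \ref{sec:graphs} bounds the graphs built from their cumulants. Section \ref{sec:limit} derives the melonic equation, and Section \ref{sec:solve} solves it.

\section{Fermionic tensor models}\label{sec:models}

\subsection{Melonic Hamiltonians}

Let $\psi_1,\dots,\psi_n$ be self-adjoint operators with $\{\psi_i,\psi_j\}=\delta_{ij}$, and let $\tr$ be the normalised trace on their Clifford algebra. Fix an even integer $q\ge4$. A real antisymmetric tensor $T$ of rank $q$ defines a Hamiltonian and a free energy,
\[
H=i^{q/2}\sum_{i_1<\dots<i_q}T_{i_1\dots i_q}\psi_{i_1}\cdots\psi_{i_q},
\qquad f_n(\beta)=\frac1n\log\tr\, e^{-\beta H}.
\]
For an $n\times n$ matrix we write $\|X\|$ for the operator norm, $\tau(X)=\frac1n\sum_iX_{ii}$ and $|X|_2^2=\tau(X^*X)$. The Euclidean norm of a tensor is $\|B\|_2$. A \emph{flattening} of a tensor is the matrix obtained by splitting its indices into two non-empty groups. The \emph{melon map} is the symmetric multilinear map
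\[
\Phi(X_1,\dots,X_{q-1})_{ij}=\frac1{(q-1)!}\sum_{k,l}T_{ik_1\dots k_{q-1}}T_{jl_1\dots l_{q-1}}\prod_a(X_a)_{k_al_a}.
\]
We abbreviate $\Phi(X)=\Phi(X,\dots,X)$.

\begin{definition}\label{def:melonic}
A sequence of Hamiltonians with $n\to\infty$ is \emph{melonic with coupling $J>0$} if, for some $\gamma=Cn^{-c}$ with $c>0$:
\begin{itemize}
\item[(M1)] $\|\Phi(1)-J^2\|\to0$;
\item[(M2)] the flattenings of $T$ with at least two indices in each group have norm at most $\gamma$;
\item[(M3)] $|\av{T,B_1\otimes\dots\otimes B_r}|\le\gamma\, n^{1-r/2}\prod_a\|B_a\|_2$ for any $r\ge2$ tensors of positive even ranks adding up to $q$.
\end{itemize}
\end{definition}
For $q=4$, conditions (M2) and (M3) coincide.

\subsubsection*{The Gurau--Witten model}
Let $D=q-1$. There are $q$ tensors $\psi^0,\dots,\psi^D$ of rank $D$ and size $N$, so that $n=qN^D$. Any two of them share one index, and
\[
H=i^{q/2}JN^{-D(D-1)/4}\sum\psi^0\psi^1\cdots\psi^D .
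\]

\subsubsection*{The Klebanov--Tarnopolsky model}
Here $q=4$, $n=N^3$ and, up to an additive constant,
\[
H=\pm\frac J4N^{-3/2}\sum\psi_{abc}\psi_{ade}\psi_{fbe}\psi_{fdc}.
\]

\subsubsection*{The multi-tetrahedral model}
Let $q=4$ and let $N\ge5$ be prime. Label $n=N^3$ fermions by the polynomials $p$ of degree at most two over $\mathbb F_N$. For an ordered triple $t=(t_1,t_2,t_3)$ of distinct points, the values $p(t_1),p(t_2),p(t_3)$ can serve as tensor indices. The corresponding tetrahedron $\Delta^t_{p_0p_1p_2p_3}$ equals $1$ if
\[
p_0(t_a)=p_a(t_a)\quad\text{and}\quad p_b(t_a)=p_c(t_a)\qquad\text{whenever }\{a,b,c\}=\{1,2,3\},
\]
and $0$ otherwise. With $h=\lfloor\log N\rfloor$, we set
\begin{equation}\label{eq:multi}
T=\frac{J}{\sqrt{hN^3}}\sum_{\alpha=1}^h\ \sum_{t\text{ ordering of }(3\alpha,3\alpha+1,3\alpha+2)}\mathrm{sgn}(t)\,\Delta^t .
\end{equation}
This tensor is antisymmetric, because $\Delta^t$ is invariant under double transpositions and permuting $p_1,p_2,p_3$ permutes $t$. Taking $h=1$ instead gives the Klebanov--Tarnopolsky model. In that case only three values of $p$ are used and $N$ may be any integer.

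\begin{lemma}
The three models are melonic with coupling $J$.
\end{lemma}
\begin{proof}
For the Gurau--Witten model, $\Phi(1)=J^2$. The tensor $T$ is a sum of $q!$ products of Kronecker symbols along the edges of a complete graph. Contract one of them with unit tensors on $r$ groups of vertices. Each edge inside a group is a partial trace and costs $N^{1/2}$. The $e$ other edges cost nothing, by the Cauchy--Schwarz inequality. With the prefactor, the result is at most $JN^{(D-e)/2}$.

If each group has between $2$ and $q-2$ vertices, then $e\ge r(D-1)$. For $r=2$ this gives $JN^{1-D/2}\le JN^{-1/2}$. For $r\le q/2$ it gives $JN^{D(1-r/2)}N^{(r-D)/2}\le JN^{D(1-r/2)}N^{-1/2}$. Thus (M2) and (M3) hold.

For \eqref{eq:multi}, the same bound gives $6J\sqrt{h/N}$ in (M2). In $\Phi(1)$, the terms pairing a triple $t$ with itself add up to $J^2$. Let $t'\ne t$, and choose $a$ such that $\{t'_b,t'_c\}\neq\{t_b,t_c\}$. Given $p_0$, the solutions of $\Delta^t=1$ are parametrised by three free values. Changing the value $p_b(t_a)=p_c(t_a)$ fixes $p_a$, and changes $p_b,p_c$ at every point other than $t_b,t_c$. One of the conditions $p_a(t'_b)=p_c(t'_b)$, $p_a(t'_c)=p_b(t'_c)$ therefore determines this value.

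The matrix $N^{-3}\sum_{p_1,p_2,p_3}\Delta^t_{p_0p_1p_2p_3}\Delta^{t'}_{p_0'p_1p_2p_3}$ thus has row and column sums at most $1/N$. Hence $\|\Phi(1)-J^2\|\le6hJ^2/N$.
\end{proof}

\subsection{The melonic equation}

To allow for any pattern of symmetry breaking, the propagator must be a matrix. Fix a non-principal ultrafilter on our sequence. Let $\cM$ be the algebra of norm-bounded sequences of $n\times n$ matrices, modulo those with $\lim|X|_2=0$. It is a finite von Neumann algebra, on which $\tau$, the transposition and $\Phi$ are defined. In $\cM$,
\begin{equation}\label{eq:Phi}
\|\Phi(X_1,\dots,X_{q-1})\|\le J^2\prod_a\|X_a\|,\qquad
|\Phi(X_1,\dots,X_{q-1})|_2\le J^2|X_1|_2\prod_{a>1}\|X_a\| .
\end{equation}
Both bounds follow from (M1). For the second, apply the Cauchy--Schwarz inequality to $\av{T,(Y\otimes X_1\otimes\dots\otimes X_{q-1})T}$, with $Y$ on one side and the $X_a$ on the other.

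\begin{definition}\label{def:sol}
A \emph{solution} at inverse temperature $\beta$ is a function
\[
G(s)=\int\frac{e^{-sE}}{1+e^{-\beta E}}\,\rho(dE),\qquad 0\le s\le\beta,
\]
where $\rho$ is a positive $\cM$-valued measure of mass $1$ with $\rho(-dE)=\rho(dE)^{\top}$, such that
\begin{equation}\label{eq:SD}
\big(-i\omega-\hat\Sigma(\omega)\big)\,\hat G(\omega)=1,\qquad \Sigma(s)=\Phi(G(s)).
\end{equation}
Here $\hat G(\omega)=\int_0^\beta e^{i\omega s}G(s)\,ds$ and $\omega\in\frac\pi\beta(2\mathbb Z+1)$.
\end{definition}

For a scalar function $g$ one has $\Sigma=J^2g^{q-1}$, and \eqref{eq:SD} is the SYK equation. The next lemma is known \cite[Lemma 2.4]{He}; we recall a short proof.

\begin{lemma}\label{lem:scalar}
For every $\beta>0$ there is exactly one scalar solution $g_\beta$.
\end{lemma}
\begin{proof}
The scalar functions given by symmetric measures of mass at most $1$ form a compact convex subset of $L^2(0,\beta)$. For $g$ in this set, $J^2g^{q-1}$ has the same form, with a finite measure whose Stieltjes transform we call $S$. Then $-1/(z+S(z))$ is the Stieltjes transform of a symmetric probability measure. This defines a continuous map of the set into itself, which has a fixed point by Schauder's theorem.

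For $\omega>0$, a solution has $\hat g=ix$ and $\hat\Sigma=iy$, with $y\ge0$ and $x=1/(\omega+y)$. For two solutions, Parseval's identity thus gives $\int(g_1-g_2)(g_1^{q-1}-g_2^{q-1})\le0$. Hence $g_1=g_2$.
\end{proof}

The SYK free energy is
\[
f_{\rm SYK}(\beta)=\frac{J^2}{q}\int_0^\beta db\int_0^bg_b(s)^q\,ds .
\]

\subsection{Results}

\begin{theorem}[Non-perturbative melonic dominance]\label{thm:general}
A melonic sequence satisfies $\|H\|\le Cn$. Let $f=\lim f_n$ along the ultrafilter; it is convex and Lipschitz. For every $\beta>0$ there is a solution $G$ such that
\[
\frac1q\int_0^\beta\tau\big(\Sigma(\beta-s)G(s)\big)\,ds
\]
lies between the left and right derivatives of $f$ at $\beta$.
\end{theorem}

\begin{theorem}[Witten's equivalence]\label{thm:GW}
For every melonic sequence and $0\le\beta J\le\pi/\sqrt2$,
\[
\lim_{n\to\infty}f_n(\beta)=f_{\rm SYK}(\beta).
\]
This applies to the Gurau--Witten model of every odd rank $D\ge3$ and to the Klebanov--Tarnopolsky model.
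\end{theorem}

\begin{theorem}[SYK without disorder]\label{thm:all}
For the multi-tetrahedral model \eqref{eq:multi}, $f_n(\beta)\to f_{\rm SYK}(\beta)$ for every $\beta\ge0$.
\end{theorem}

\section{States with small fluctuations}\label{sec:pin}

This section concerns arbitrary fermionic Hamiltonians. Definition \ref{def:melonic} plays no role in it.

\subsection{Fermionic calculus}

Polynomials are written in the basis of monomials with distinct indices, and substitutions are made in this basis. Let $\partial_i$ be the graded commutator with $\psi_i$, and let $\partial_I$ be the product of the $\partial_i$ over a set $I$. If $X,Y$ have definite parity and one of them depends only on the $\psi_i$, their graded commutator is
\begin{equation}\label{eq:comm}
XY\mp YX=\sum_{I\ne\emptyset}\pm\,\partial_IX\,\partial_IY .
\end{equation}
The signs depend only on $|I|$ and the parities. For two monomials with $k$ common generators, this is the identity $1-(-1)^k=-\sum_{j\ge1}\binom kj(-2)^j$. If $X$ is self-adjoint, each $\partial_IX$ is self-adjoint or skew-adjoint.

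\begin{lemma}\label{lem:shift}
Let $y_1,\dots,y_n$ be further Majorana operators. If $U$ is a polynomial of degree at most $m$, or a column of such polynomials, then $\|U(\psi+\epsilon y)-U(\psi)\|\le C_m\epsilon\|U\|$ for $0\le\epsilon\le1$.
\end{lemma}
\begin{proof}
Take a third family $z$. If $a^2+b^2+c^2=1$, then $a\psi+by+cz$ is a Majorana family. A partial trace over $z$ gives $\|U(a\psi+by)\|\le\|U\|$ on the unit disc. This bounds the coefficients of $U(a\psi+by)$ as a polynomial in $(a,b)$.
\end{proof}

Let $\av\cdot$ be an even state. Its cumulants are defined by writing $\av{\psi_{i_1}\cdots\psi_{i_k}}$ as a signed sum over the partitions of the factors into even \emph{blocks}, with one cumulant per block. By the anticommutation relations, the cumulants of order at least $4$ are antisymmetric, while $\av{\psi_i\psi_j}+\av{\psi_j\psi_i}=\delta_{ij}$.

The Wick products are defined by writing the operator $\psi_{i_1}\cdots\psi_{i_k}$ as a signed sum over families of disjoint even blocks. Each term has one cumulant per block, times the Wick product of the remaining factors. The usual rules hold. In an expectation, one omits the partitions with a block inside a single Wick product, and derivations act on Wick products factor by factor. For a tensor $B$ we set $\wick B=\sum B_{i_1\dots i_k}\wick{\psi_{i_1}\cdots\psi_{i_k}}$.

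\subsection{The pinning proposition}

From now on, $L$ denotes any quantity of the form $C_{m,\epsilon}(\log n)^{C_m}$.

\begin{proposition}\label{prop:pin}
Fix $m$ and $0<\epsilon<1$. Let $U$ be an even self-adjoint polynomial of degree at most $m$, with $\|U\|\le n^m$. There is a larger finite Clifford algebra, containing further Majorana operators $y_1,\dots,y_n$, and an even Hamiltonian
\[
\bH=U+W+P+\bH',\qquad W=U(\psi+\epsilon y)-U(\psi),\qquad\|P\|\le e^{-n},\qquad[\bH',\psi_i]=0,
\]
whose Gibbs state $\av\cdot\propto\tr(e^{-\bH}\,\cdot)$ has the following properties.
\begin{enumerate}
\item Every flattening of a cumulant of the $\psi_i$ of order at most $m$ has norm at most $L$.
\item For all real $\lambda$, \ $\log\tr\,e^{-(1+\lambda)U}-\log\tr\,e^{-U}\ge-\lambda\av U-2\|W\|-2$.
\end{enumerate}
\end{proposition}

The proof takes up the rest of this section.

\subsubsection*{A lattice of copies}

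Let $\Lambda=(\mathbb Z/2\ell\mathbb Z)^3$ with $\ell\ge2$. Give its bonds signs $\sigma(x,z)=-\sigma(z,x)$ whose product is $-1$ around every plaquette and every straight loop. For instance, take $\sigma(x,x+e_\mu)=(-1)^{x_1+\dots+x_{\mu-1}}$, with an extra sign on the bonds that wrap around.

Each site carries a family $\psi_x$ of $n$ Majorana operators, with $\psi_0=\psi$. Each ordered pair of neighbours carries families $y^j_{xz}$, for $0\le j\le\jm$. Put
\[
\phi_x=\psi_x+\kappa\sum_{z\sim x}\sum_jy^j_{xz},\qquad\kappa^2=\frac{\epsilon^2}{6(\jm+1)},
\]
so that $\phi_0=\psi+\epsilon y$. For a polynomial $B$, let $B_x$ be $B$ on even sites, and $B$ with conjugated coefficients on odd sites. We define
\[
\bH=\sum_x\big(U_x(\phi_x)+P_x(\psi_x)\big)+\sum_{\{x,z\}}\sum_ji\,\sigma(x,z)\,2^j\,y^j_{xz}\cdot y^j_{zx}.
\]
Here $P=\sum_\alpha p_\alpha B^\alpha$, where $B^\alpha$ runs over a basis of even self-adjoint monomials of degree at most $m$, and $0\le p_\alpha\le\eta$. We will choose $\jm$, $\eta$, $\ell$ and $(p_\alpha)$, in this order.

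Expand around the quadratic term. The Dyson series converges and gives a Grassmann Gaussian expectation $\bE[\,\cdot\,e^{-S}]$, where $S=\sum_x\int_0^1\big(U_x(\phi_x(s))+P_x(\psi_x(s))\big)ds$. The covariances are diagonal in the index $i$, and real on each site. Between different sites, the only non-zero ones are, for $x\sim z$,
\[
\bE[\phi_{x,i}(s)\phi_{z,i}(s')]=i\sigma(x,z)\,b(s-s'),\qquad
b(s)=\kappa^2\sum_j\frac{\sinh\big(2^j(\frac12-|s|)\big)}{2\cosh2^{j-1}} .
\]
For $\omega\in\pi(2\mathbb Z+1)$ and $\delta=2^{-\jm}$,
\[
\hat b(\omega)=\kappa^2\sum_j\frac{2^j}{\omega^2+4^j}\ \ge\ \frac{\kappa^2}4\min\Big(\frac1{|\omega|},\frac1{\delta\omega^2}\Big).
\]
Let $u(s)$ equal $\frac12$ on $[\delta,1-\delta]$ and decrease linearly to $0$ at both ends of $[0,1]$. Then $|\hat u(\omega)|$ is at most a constant times the same minimum. Therefore
\begin{equation}\label{eq:K}
K:=\sum_\omega\frac{|\hat u(\omega)|^2}{\hat b(\omega)}\le C\,\frac{\jm^2}{\epsilon^2}.
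\end{equation}
This bound is the reason for using all the scales $2^j$.

We add Gaussian Grassmann variables $\xi_{x,i}$, whose only non-zero covariance is $\bE[\xi_{x,i}\phi_{x,i}(s)]=u(s)$. They will approximate the operators $\psi_{x,i}$. We write $\nu(X)=\bE[Xe^{-S}]/\bE[e^{-S}]$.

\subsubsection*{Reflection positivity}

Cut $\Lambda$ into two halves by a pair of opposite planes crossing bonds, and let $\theta$ be the reflection. There are signs $\varsigma(x)$ on the left half such that
\[
\varsigma(x)\varsigma(z)=-\sigma(x,z)\sigma(\theta x,\theta z)\ \text{ for }x\sim z,\qquad
\varsigma(x)=\sigma(x,\theta x)\ \text{ for }x\sim\theta x .
\]
Indeed, the first condition is consistent around the plaquettes and straight loops of the left half. Its compatibility with the second is the condition on the plaquettes and straight loops that cross the planes.

Let $\Theta$ be the antilinear, order-reversing map that sends each left variable $\chi_x$ to $i\varsigma(x)\chi_{\theta x}$. Then $\bE[\Theta X]=\overline{\bE[X]}$, and $\Theta B_x=B_{\theta x}$ for even $B$. In particular $S=S_-+\Theta S_-$, where $S_-$ is the left part of $S$. It follows that $\av{B_x(\psi_x)}$ does not depend on $x$ when $B$ is even and self-adjoint.

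On the left variables, the form $\bE[\Theta(\chi)\chi']$ equals $b(s-s')$ between $\phi_{x,i}(s)$ and $\phi_{x,i}(s')$ for boundary sites $x$, and vanishes otherwise. It is non-negative, so it defines a Hilbert space $\mathfrak h$. Map the Gaussian Wick monomial in $\chi_1,\dots,\chi_k$ to the vector $\chi_1\wedge\dots\wedge\chi_k$ of the Fock space over $\mathfrak h$. By Wick's theorem, the resulting linear map $F$ satisfies
\[
\bE[\Theta(X')X]=\av{F(X'),F(X)} .
\]
It extends to $Xe^{-S_-}$, because $\|F(XS_-^k)\|$ grows at most exponentially in $k$.

Let $x$ be a boundary site. The image of $\xi_{x,i}$ in $\mathfrak h$ is zero. By \eqref{eq:K}, its covariance with the left variables is the scalar product with a vector of $\mathfrak h$ of squared norm $K$. These vectors are orthogonal for different $(x,i)$. Hence
\begin{equation}\label{eq:annih}
F(\xi_{x,i}X)=a_{x,i}F(X),
\end{equation}
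where the $a_{x,i}$ are annihilation operators with $\{a_{x,i},a^*_{z,j}\}=K\delta_{xz}\delta_{ij}$. We rescale $F$ so that $\Omega=F(e^{-S_-})$ is a unit vector.

\subsubsection*{The infrared bound}

Let $B$ be even and self-adjoint, of degree at most $m$. Let $R$ be the maximum of $|\av{\Omega,[B_x(a_x),B_x(a_x)^*]\,\Omega}|$ over all cuts and boundary sites. For a real antisymmetric function $g$ on the bonds, define
\[
Y(g)=\sum_{\{x,z\}}g(x,z)\big(B_x(\xi_x)-B_z(\xi_z)\big),\qquad
Q(g)=R\sum_{\{x,z\}}g(x,z)^2-\mathrm{Re}\,\nu\big(Y(g)^2\big).
\]
We claim that $Q\ge0$.

Given a cut, write $Y(g)=X+\Theta X'+Z-\Theta Z$. Here $X$ collects the left bonds, $\Theta X'$ the right bonds and $Z-\Theta Z$ the crossing bonds. Set
\[
v=F(Xe^{-S_-}),\qquad v'=F(X'e^{-S_-}),\qquad\zeta=Z(a),\qquad w=(\zeta^*-\zeta)\Omega .
\]
By \eqref{eq:annih},
\[
\nu\big(Y(g)^2\big)=\nu(X^2)+\overline{\nu(X'^2)}+2\av{v',v}+2\av{w,v}-2\av{v',w}-\|w\|^2+\av{\Omega,[\zeta,\zeta^*]\Omega}.
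\]
Let $g^+$ and $g^-$ be obtained by reflecting the left and the right part of $g$, with value zero on the crossing bonds. Then $\nu(Y(g^+)^2)=2\,\mathrm{Re}\,\nu(X^2)+2\|v\|^2$, and similarly for $g^-$. Thus
\[
\mathrm{Re}\,\nu\big(Y(g)^2\big)-\tfrac12\nu\big(Y(g^+)^2\big)-\tfrac12\nu\big(Y(g^-)^2\big)
=\av{\Omega,[\zeta,\zeta^*]\Omega}-\|v-v'-w\|^2 .
\]
Even polynomials at different sites commute. The right side is therefore at most $R\sum g^2$, summed over the crossing bonds. This gives $Q(g)\ge\frac12Q(g^+)+\frac12Q(g^-)$.

Now restrict the values of $g$ to a finite symmetric set containing $0$, and take a minimiser of $Q$ with the fewest non-zero bonds. If it has one, cut through it. Both $g^\pm$ are then minimisers, and one of them has fewer non-zero bonds. So the minimum is $Q(0)=0$, which proves the claim.

Take for $g$ the electric flow from the origin to the uniform measure on $\Lambda$. Its energy $\sum g^2$ is the diagonal value of the Green function of the torus, which is bounded in dimension three. We obtain
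\begin{equation}\label{eq:IR}
\mathrm{Re}\,\nu\Big(\Big(B(\xi_0)-\frac1{|\Lambda|}\sum_xB_x(\xi_x)\Big)^2\Big)\le CR .
\end{equation}
Moreover, normal ordering and \eqref{eq:annih} give
\begin{equation}\label{eq:R}
\av{\Omega,[B_x(a_x),B_x(a_x)^*]\,\Omega}=\sum_{I\ne\emptyset}\pm K^{|I|}\,\nu\big(\Theta(\partial_IB_x(\xi_x))\,\partial_IB_x(\xi_x)\big).
\end{equation}

\subsubsection*{Back to operators}

By integration by parts, inserting $\xi_{x,i}$ applies $\int u(s)\,\delta/\delta\phi_{x,i}(s)\,ds$ to $e^{-S}$. Inserting the operator $\psi_{x,i}$ at time $1$ applies $\frac12\int\big(\delta/\delta\phi_{x,i}(s)+\delta/\delta\psi_{x,i}(s)\big)ds$.

For a monomial of degree at most $2m$ with distinct indices, both operations give integrals of time-ordered Gibbs expectations of at most $2m$ derivatives of $U$ and $P$. By H\"older's inequality, each such expectation is at most the product of the operator norms. The $\nu$-expectation of the monomial in $\xi$ and the Gibbs expectation of the monomial in $\psi$ thus differ by at most $n^{C_m}(\delta+\eta)$, uniformly in $\Lambda$.

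The Grassmann square of $B$ differs from its operator square by $\sum_{I\ne\emptyset}\pm2^{-|I|}(\partial_IB)^2$. We bound the terms of \eqref{eq:R} by the Cauchy--Schwarz inequality in the Gibbs state. With $\bar B=|\Lambda|^{-1}\sum_xB_x(\psi_x)$, the bound \eqref{eq:IR} becomes
\begin{equation}\label{eq:var}
\mathrm{Var}(B)\le C_m(1+K)^m\Big(\sum_{I\neq\emptyset}\av{(\partial_IB)^*\partial_IB}+n^{C_m}(\delta+\eta)\|B\|_1^2\Big)+2\,\mathrm{Var}(\bar B).
\end{equation}
Here $\|B\|_1$ is the sum of the moduli of the coefficients of $B$.

The source $P$ removes the last term. Let $X_\alpha=\sum_xB^\alpha_x(\psi_x)$, and let $d_\alpha=\partial^2_{p_\alpha}\log\tr\,e^{-\bH}\ge0$ be its Duhamel variance. Since $\int_0^\eta d_\alpha\,dp_\alpha\le2|\Lambda|$, some choice of $(p_\alpha)$ has $d_\alpha\le C_{n,\eta}|\Lambda|$ for all $\alpha$. The spectral representation and the bound $\frac x2\coth\frac x2\le1+\frac{x^2}{12}$ give Harris' inequality \cite{Har},
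\[
\mathrm{Var}(X_\alpha)\le d_\alpha+\tfrac1{12}\av{[X_\alpha,[\bH,X_\alpha]]}.
\]
By locality, the right side is $O(|\Lambda|)$ at fixed $n,\jm,\eta$. Hence $\mathrm{Var}(\bar B)=O(\|B\|_1^2/|\Lambda|)$.

\subsubsection*{End of the proof}

The Wick polynomial of a unit tensor of rank at most $m$ has $\|\cdot\|_1\le C_mn^{m/2}$. Take $\jm=\lceil C\log n\rceil$ with $C$ large, then $\eta$ small, then $\ell$ large. In this way $K\le L$, $\|P\|\le e^{-n}$, and the two error terms of \eqref{eq:var} are at most $1$ for all such polynomials.

We show by induction on the rank $k\le m$ that
\[
\av{(\wick B)^*\,\wick B}\le L\|B\|_2^2 .
\]
The operators $\partial_I\wick B$ are Wick polynomials of lower rank, and the squared norms of their tensors add up to at most $C_m\|B\|_2^2$. For even $k>0$, apply \eqref{eq:var} to the real and imaginary parts of $\wick B$, which have mean zero. For odd $k$, use $X^*X\le\{X^*,X\}$ and \eqref{eq:comm}.

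The matrix of expectations of a product of two Wick monomials therefore has norm at most $L$. It equals a flattening of one cumulant, plus tensor products of flattenings of lower cumulants. A second induction gives the first property.

Finally, the function $\log\tr\exp\big(-\bH-\lambda\sum_xU_x(\psi_x)\big)$ is convex in $\lambda$, with slope $-|\Lambda|\av U$ at zero. Up to a constant independent of $\lambda$, it is within $|\Lambda|(\|W\|+1)$ of $|\Lambda|\log\tr\,e^{-(1+\lambda)U}$. This gives the second property. \qed

\section{Graph bounds}\label{sec:graphs}

We now fix a melonic sequence. In this section $\av\cdot$ is a state given by Proposition \ref{prop:pin}, with $m$ large enough for the graphs at hand. The constants $C$ may depend on these graphs and on $\beta$, but \emph{not on $n$, $m$ or $\epsilon$}. This is what will allow us to remove $W$.

\subsection{Orderings}

Let $\cG$ be a connected multigraph without loops, with a tensor at each vertex. An ordering of its vertices is \emph{admissible} if every vertex but the first has an earlier neighbour, and every vertex but the last has a later one. Contracting the tensors in this order bounds the amplitude:
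\begin{equation}\label{eq:order}
|A(\cG)|\le\|\text{first}\|_2\,\|\text{last}\|_2\prod_{\text{other }v}\big\|\text{flattening of $v$ into earlier and later lines}\big\| .
\end{equation}
A vertex is \emph{balanced} if it has at least two earlier and two later lines. By (M2), a balanced vertex carrying $T$ contributes a factor $\gamma$.

We use two classical results.
\begin{itemize}
\item A connected graph without cut vertex has an admissible ordering from one end of any given line to the other \cite{LEC}.
\item Let $\mathcal A$ be a set of terminal vertices in a graph. The maximal number of vertex-disjoint paths joining distinct terminals is $\min_X\big(|X|+\sum_Y\lfloor|Y\cap\mathcal A|/2\rfloor\big)$. Here $X$ is a set of vertices, and $Y$ runs over the components left after its removal \cite{Gal}.
\end{itemize}

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item Let $s\neq t$ be vertices such that, for every $v$, each component of $\cG-v$ contains $s$ or $t$. Then there is an admissible ordering from $s$ to $t$. If all degrees are even, every cut vertex is balanced in it.
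\item Suppose that $\cG$ has no cut vertex. Let $v$ have degree $q$, and let $t\ne v$. Then $v$ is balanced in some admissible ordering ending at $t$, or else $v$ has a \emph{partner}: a vertex $u$ such that each component of $\cG-\{u,v\}$ is joined to $v$ by exactly one line.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Adding a line $st$ removes all cut vertices, so the ordering exists. If $v$ is a cut vertex, the component of $s$ in $\cG-v$ precedes $v$, and the component of $t$ follows it. Each is joined to $v$ by a positive even number of lines.

2. Split $v$ into $q$ terminals of degree one. The graph stays connected. Suppose there are two disjoint paths between terminals. Their interiors can be grown into a partition of $\cG-v$ into connected sets $S$ and $S'\ni t$, each joined to $v$ by at least two lines. Contracting $S'\cup\{v\}$, or $S\cup\{v\}$, to a point gives a graph without cut vertex. By the first part, we can order $S$, then $v$, then $S'$ admissibly.

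Otherwise the minimum above equals $1$. As $q\ge4$, it is attained at a set $X=\{u\}$, and each remaining component contains at most one terminal. Such a $u$ is not a terminal. It is a partner of $v$, because it is not a cut vertex of $\cG$.
\end{proof}

\subsection{Networks and diagrams}

A \emph{network} is a graph with $q$-valent vertices carrying $T$, and bivalent vertices carrying matrices of norm at most $1$. Some of its lines are open and carry a free index. Others end on \emph{leaves}, which carry operators $\psi$, multiplied in a prescribed order. The expectation of a network is a signed sum of \emph{diagrams}. A diagram is obtained by partitioning the leaves into blocks, and merging each block into a vertex that carries its cumulant.

All degrees in a diagram are even, and all its tensors have Euclidean norm at most $L\sqrt n$.

Let $\cN$ be a network with two open lines, each component of which has an open line. We join the open lines to a vertex $\infty$. The \emph{reduced expectation} $\red\cN$ is the $n\times n$ matrix obtained by summing only the diagrams without cut vertex.

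\begin{definition}
A matrix $X$ is \emph{small} if $\|X\|\le L$ and $|X|_2\le L\gamma$. It is \emph{tame} if it is the sum of a small matrix and a matrix of norm at most $C$.
\end{definition}

Every diagram of $\red\cN$ has norm at most $L$. To see this, split $\infty$ into two unit vectors and use Lemma \ref{lem:order}.1. If one of its $T$-vertices has no partner, the diagram is small. To see this, place a test matrix at $\infty$ and use Lemma \ref{lem:order}.2 with $t=\infty$.

If $\cN$ is connected, its \emph{core} $\Gamma$ is the maximal $2$-connected subgraph of $\cN\cup\{\infty\}$ that contains $\infty$. The rest of $\cN$ consists of connected \emph{branches}, each attached to a single vertex of $\Gamma$. A branch may be a bare leaf.

\begin{lemma}\label{lem:factor}
Let $\cN$ be connected. If some branch is attached by several lines, $\red\cN$ is small. Otherwise, up to a small matrix, $\red\cN$ is a sum over the matchings of branches attached to distinct vertices. The term of a matching is the amplitude of $\Gamma$, with the fermionic sign of the matching and a line carrying $\red{ZZ'}$ for each matched pair $Z,Z'$.
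\end{lemma}
\begin{proof}
Take a diagram $\cG$ of $\red\cN$ in which every $T$-vertex has a partner. Let $Y$ be a component of $\cG-\Gamma$, adjacent to $v\in\Gamma$. Then $v$ is a $T$-vertex; let $u$ be its partner. The set $\Gamma-v$ is connected and joined to $v$ by at least two lines, so $u\in\Gamma$.

Each component of $\Gamma-\{u,v\}$ is joined to $v$ by a line of $\Gamma$. The component of $\cG-\{u,v\}$ containing $Y$ thus avoids $\Gamma$, and equals $Y$. So $Y$ is joined to $v$ by one line, and otherwise only to $u$. It is joined to $u$ because $v$ is not a cut vertex. The same argument at $u$ shows that it is joined to $u$ by one line.

Hence each component of $\cG-\Gamma$ contains exactly two branches, attached by single lines. The sum of all diagrams without cut vertex that have this property factorises as stated. The other diagrams are small.
\end{proof}

Let $Z$ be a connected network with one open line. It has an odd number of leaves. Expand their product into Wick products. Each term has a graph, made of $Z$, the blocks, and a vertex $\infty$ joined to the open line and to all leaves of the Wick product. A \emph{lobe} is a component of this graph minus a vertex that does not contain $\infty$, the vertex removed being different from $\infty$.

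We let $[Z]=([Z]_i)_{i\le n}$ be the sum of the terms without lobe. When the leaves of $Z$ precede those of $Z'$,
\begin{equation}\label{eq:bracket}
\av{[Z]_i[Z']_j}=\red{ZZ'}_{ij}.
\end{equation}
Indeed, a block that meets both $Z$ and $Z'$ stays connected to $\infty$ when any other vertex is removed.

\begin{lemma}\label{lem:tame}
Every reduced expectation is tame.
\end{lemma}
\begin{proof}
First, for connected $\cN$, if all the matrices $\red{ZZ'}$ of Lemma \ref{lem:factor} are tame, then so is $\red\cN$. Their bounded parts contribute a norm at most $C$, by \eqref{eq:order}. A term containing a small part is small: start the ordering at that part.

It remains to treat $\red{ZZ'}$, for any order of the leaves. We argue by induction on the larger of the numbers of $T$-vertices of $Z$ and $Z'$. Changing how the leaves of $Z$ and $Z'$ are interleaved only affects the overall sign and the blocks of size two. It adds reduced expectations of connected networks, in which some leaves of $Z$ are joined to leaves of $Z'$ through identity matrices. Each branch of such a network is a part of $Z$ or of $Z'$ with fewer $T$-vertices, and there is no branch if $Z,Z'$ have no $T$-vertex. These terms are therefore tame.

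Apply this to the exchange of $Z$ with its adjoint. By \eqref{eq:bracket}, the matrix
\[
\av{[Z]_i[Z]_j^*}+\av{[Z]_j^*[Z]_i}
\]
is tame. Both terms are positive matrices. A positive matrix lying below a tame one is tame, by comparison of eigenvalues. So $\av{[Z]_i[Z]_j^*}$ is tame. By polarisation so is \eqref{eq:bracket}, and then so is $\red{ZZ'}$ for any interleaving.
\end{proof}

\subsection{Bounds on the Hamiltonian}

\begin{lemma}\label{lem:norm}
For $1\le r\le q$, the operator $O_r=\sum_{|I|=r}(\partial_IH)^*\partial_IH$ has norm at most $Cn$. Moreover $\|H\|\le Cn$.
\end{lemma}
\begin{proof}
Let $r\ge2$. Apply Proposition \ref{prop:pin} to $U=-n^2O_r/\|O_r\|$, with $\lambda=-1$. By Lemma \ref{lem:shift}, $\av U\le-n^2+n+C\epsilon n^2+2$. For a small fixed $\epsilon$ and large $n$, this gives $\|O_r\|\le2\av{O_r}$.

The network of $O_r$ has two $T$-vertices joined by $r$ lines. If a diagram has blocks attached to only one of them, absorb these blocks into that vertex. Its norm becomes at most $L\gamma\sqrt n$, by (M3). Ordering from one $T$-vertex to the other then bounds the amplitude by $L\gamma n$. The other diagrams have no cut vertex. Their sum is the trace of the reduced expectation obtained by opening one of the $r$ lines. By Lemma \ref{lem:tame}, $\av{O_r}\le(C+L\gamma)n$.

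Each $\partial_iH$ is odd and skew-adjoint. So \eqref{eq:comm} expresses $O_1$ as a combination of the $O_r$ with $r\ge2$. Finally, $qH=\sum_i\psi_i\partial_iH$ gives $q\|H\|\le\sqrt{n\|O_1\|}$.
\end{proof}

\subsection{The equation of motion}

From now on $U=\beta H$. We have
\[
i[H,\psi_i]=\frac{c_q}{(q-1)!}\sum_kT_{ik_1\dots k_{q-1}}\psi_{k_1}\cdots\psi_{k_{q-1}},\qquad c_q=-i^{q/2+1}.
\]
Let $\cL$ be the derivation that replaces one leaf of a network by this expression. Then $\cL^k\psi$ is a combination of rooted plane trees of $T$-vertices.

\begin{lemma}\label{lem:motion}
For two such trees $Z,Z'$ and a matrix with $\|M\|\le1$,
\[
\frac1n\Big|\sum_{i,j}M_{ij}\Big\langle[Z']_i\,\Big(i\big[\bH,[Z]_j\big]-\beta\,[\cL Z]_j\Big)\Big\rangle\Big|\le C\epsilon+L\gamma .
\]
The same holds with $\beta H$ in place of $\bH$.
\end{lemma}
\begin{proof}
The term $\bH'$ does not contribute, and the contribution of $P$ is exponentially small.

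\emph{The term $\beta H$.} The commutator replaces one leaf of the Wick product in $[Z]$ by a new vertex $w$. Call $t$ the vertex that carries $M$. We obtain the diagrams of $Z'M\,\cL Z$ in which the blocks made only of old leaves of $Z$, or only of leaves of $Z'$, form no lobe. These include all the diagrams without cut vertex, whose sum is the term in $[\cL Z]$.

In any other one, a component of $\cG-v$ that misses $t$ either contains $w$ or is a block attached only to $w$. Absorb such blocks into $w$, and apply Lemma \ref{lem:order}.1 from $w$ to $t$. If a block was absorbed, (M3) gives a factor $\gamma$. If not, there is still a cut vertex. It cannot be a block, as the network is connected, nor a bivalent vertex, as all degrees are even. It is thus a balanced $T$-vertex. In both cases the amplitude is at most $L\gamma n$.

\emph{The term $W$.} By \eqref{eq:comm}, we must bound $\sum_{I\neq\emptyset}|\av{X_I\,\partial_IW}|$, where $X_I=\sum_{i,j}M_{ij}[Z']_i\,\partial_I[Z]_j$. Lemmas \ref{lem:shift} and \ref{lem:norm} give $\sum_{I\ne\emptyset}(\partial_IW)^*\partial_IW\le C\epsilon^2n$. By the Cauchy--Schwarz inequality, it suffices to prove
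\[
\sum_{I\ne\emptyset}\av{X_IX_I^*}\le(C+L\gamma)n .
\]

The derivative $\partial_I$ opens some leaves of $Z$, and we may treat each choice of these leaves separately. The sum over $I$ glues the network to its mirror image along them. Call $s,t$ the two vertices that carry $M$ and its conjugate. All diagrams without cut vertex occur. Taking $s$ as the vertex $\infty$, Lemma \ref{lem:tame} bounds their sum by $(C+L\gamma)n$.

Consider any other diagram that occurs. A component of $\cG-v$ missing both $s$ and $t$ would be a lobe of one of the four trees, and lobes are excluded. Lemma \ref{lem:order}.1 applies again, with a balanced $T$-vertex, and the amplitude is at most $L\gamma n$.
\end{proof}

\section{The large $N$ limit}\label{sec:limit}

In this section we prove Theorem \ref{thm:general}. Fix $\beta>0$. Let $m\to\infty$ and $\epsilon\to0$ so slowly with $n$ that $L\gamma\to0$ in each of the countably many estimates above. Every reduced expectation then defines an element of $\cM$.

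Let $A_k=[\cL^k\psi]$; its components are self-adjoint. Let $w_{kl}\in\cM$ be the matrix $\av{A_{k,i}A_{l,j}}$. The block matrix $(w_{kl})$ is positive. Stationarity of the Gibbs state and Lemma \ref{lem:motion} give $w_{k+1,l}=-w_{k,l+1}$. Thus $w_{kl}=(-1)^lw_{k+l}$, where $w_k=w_{k0}$. We define the formal series
\[
G^>(t)=\sum_kw_k\frac{t^k}{k!},\qquad G^<(t)=\sum_k\bar w_k\frac{t^k}{k!},\qquad
R(t)=G^>(t)+G^<(t)=\sum_kr_k\frac{t^k}{k!},
\]
where the bar conjugates the entries.

\subsection{The retarded equation}

\begin{lemma}\label{lem:retarded}
As formal series, $R(0)=1$ and
\begin{equation}\label{eq:volterra}
R'(t)=-\int_0^t\Sigma^R(t-t')R(t')\,dt',
\end{equation}
where
\begin{equation}\label{eq:SigmaR}
\Sigma^R=\sum_{a=0}^{q-2}\Phi\big(R,\underbrace{G^>,\dots,G^>}_{a},\underbrace{-G^<,\dots,-G^<}_{q-2-a}\big)=\Phi(G^>)+\Phi(G^<).
\end{equation}
\end{lemma}
\begin{proof}
The second equality in \eqref{eq:SigmaR} is a telescoping sum. Let $\chi(t)=e^{t\cL}\psi$, a formal series of trees. Let $\mathcal R_{il}(t)$ be obtained from $\chi_i(t)$ by opening one leaf with index $l$, following the graded Leibniz rule. Exchanging $\psi_l$ with the leaves, as in Lemma \ref{lem:tame}, shows that $R=\red{\mathcal R}$. The equation of motion of $\chi$ gives $\mathcal R(0)=1$ and
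\[
\mathcal R'_{il}=\frac{c_q}{(q-1)!}\sum_{a=0}^{q-2}\sum_{j,k}T_{ijk_1\dots k_{q-2}}\,\chi_{k_1}\cdots\chi_{k_a}\,\mathcal R_{jl}\,\chi_{k_{a+1}}\cdots\chi_{k_{q-2}} .
\]
Iterating, $\mathcal R$ is a sum of chains of vertices at decreasing times. Each vertex bears $q-2$ branches $\chi$. The chain and $\infty$ form the core.

Apply Lemma \ref{lem:factor}. In $\cM$, only the matchings for which every vertex of the chain has a partner survive. All the branches of a vertex $v$ are then matched with those of a single vertex $u$. Two such pairs cannot cross along the chain. Otherwise the two arcs of the core between $u$ and $v$ would lie in one component of $\cG-\{u,v\}$, joined to $v$ twice.

Let the first vertex, at time $t$, be paired with a vertex at time $t'$. The part of the chain between them sums to $R(t-t')$, and the part after them to $R(t')$. A branch of the first vertex contributes $G^>(t-t')$ if it stands on the left, and $-G^<(t-t')$ if it stands on the right. This does not depend on the value of $a$ at the second vertex.

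The $q-1$ values of that $a$ and the $(q-2)!$ matchings of the branches give the normalisation of $\Phi$. The sign of the matching is $(-1)^{q/2-1}$, which cancels $c_q^2$. Exchanging the two chain indices of the second vertex gives the minus sign of \eqref{eq:volterra}.
\end{proof}

\begin{lemma}\label{lem:growth}
There is a constant $B$ such that $\|w_k\|\le2\,k!\,B^k$ for all $k$.
\end{lemma}
\begin{proof}
Positivity of $(w_{kl})$ gives $\|w_j\|\le\|r_j\|$ for even $j$, and $\|w_j\|^2\le\|w_{j-1}\|\|w_{j+1}\|$ for odd $j$. Let $k$ be even, and suppose that $\|r_j\|\le j!B^j/(j+1)^2$ for even $j\le k$. Then $\|w_j\|\le2\,j!B^j/(j+1)^2$ for all $j\le k$.

The convolution of the sequence $(j+1)^{-2}$ with itself is at most a constant times this sequence. So \eqref{eq:Phi} and \eqref{eq:volterra} give $\|r_{k+2}\|\le C(k+2)!B^k/(k+1)^2$, where $C$ depends only on $q$ and $J$. The induction closes if $B^2\ge9C$.
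\end{proof}

For each vector $v\in L^2(\cM,\tau)$, the numbers $\av{v,i^kw_kv}$ are thus the moments of a unique positive measure. By polarisation, there is a positive $\cM$-valued measure $\mu$, with an exponential moment, such that
\[
G^>(t)=\int e^{-iEt}\mu(dE),\qquad G^<(t)=\int e^{-iEt}\tilde\mu(dE),\qquad\tilde\mu(dE)=\mu(-dE)^{\top}.
\]
These functions are analytic near the real axis. Hence \eqref{eq:volterra} holds for all real $t$.

\subsection{Thermal equilibrium}

For any operator $X$ and any real $\lambda$, the Gibbs state satisfies
\[
\av{X[\bH,X^*]}\ge(1+\lambda)\av{XX^*}-e^\lambda\av{X^*X}.
\]
In an eigenbasis of $\bH$, this is the inequality $x\ge1+\lambda-e^{\lambda-x}$.

Take a polynomial $\pi(E)=\sum_k\pi_k(-iE)^k$ and $M\in\cM$. Apply the inequality to the components of $M\sum_k\pi_kA_k$, and average over them. Write $\mu_M=\tau(M\mu M^*)$ and $\tilde\mu_M=\tau(M\tilde\mu M^*)$. By Lemma \ref{lem:motion},
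\[
\int|\pi(E)|^2\Big((\beta E-1-\lambda)\,\mu_M(dE)+e^\lambda\tilde\mu_M(dE)\Big)\ge0 .
\]
Polynomials are dense in $L^2$ of a measure with an exponential moment. The measure in brackets is therefore non-negative. Optimising pointwise over rational $\lambda$ gives $\tilde\mu_M\ge e^{-\beta E}\mu_M$. As $M$ is arbitrary, $\tilde\mu\ge e^{-\beta E}\mu$. Transposing and changing $E$ to $-E$ gives the reverse inequality, so that
\[
\tilde\mu=e^{-\beta E}\mu .
\]
Thus $G^>$ extends to a bounded analytic function on the strip $-\beta<\mathrm{Im}\,t<0$, and $G^>(t-i\beta)=G^<(t)$. The function $G(s)=G^>(-is)$ has the form required in Definition \ref{def:sol}, with $\rho=\mu+\tilde\mu$.

\subsection{Proof of Theorem \ref{thm:general}}

For a frequency $\omega>0$, deforming the contour within the strip gives
\[
\hat G(\omega)=i\int_0^\infty e^{-\omega t}R(t)\,dt,\qquad\hat\Sigma(\omega)=i\int_0^\infty e^{-\omega t}\Sigma^R(t)\,dt .
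\]
The Laplace transform of \eqref{eq:volterra} is then \eqref{eq:SD}. Negative frequencies follow by taking adjoints, since a one-sided inverse in $\cM$ is an inverse. So $G$ is a solution.

Let $e=\lim\av H/n$. The identity $\sum_i\psi_i\,i[H,\psi_i]=-iqH$ and Lemma \ref{lem:motion} give $-iqe=\tau(w_{01})$, that is, $qe=\tau(G'(0))$. On $(0,\beta)$, equation \eqref{eq:SD} says that $G'$ is the antiperiodic convolution of $\Sigma$ with $G$. Hence
\[
-e=\frac1q\int_0^\beta\tau\big(\Sigma(\beta-s)G(s)\big)\,ds .
\]
By Lemmas \ref{lem:shift} and \ref{lem:norm}, $\|H\|\le Cn$ and $\|W\|\le C\epsilon n$. The second property of Proposition \ref{prop:pin} now reads $f(\beta')-f(\beta)\ge-(\beta'-\beta)e$ for all $\beta'$. This proves the theorem. \qed

\section{Solving the melonic equation}\label{sec:solve}

Suppose that the solution built in Section \ref{sec:limit} equals $g_\beta$ for all $\beta\le\beta_0$. Since $f$ is Lipschitz and $f(0)=0$, Theorem \ref{thm:general} gives $f=f_{\rm SYK}$ on $[0,\beta_0]$. If this holds for every ultrafilter, the whole sequence $f_n$ converges. It therefore suffices to prove that $G=g_\beta$.

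\subsection{High temperature: proof of Theorem \ref{thm:GW}}

Write $g=g_\beta$. The spectral representations give $\|G(s)\|\le1$, $0\le g(s)\le\frac12$ and $\|\hat G(\omega)\|,|\hat g(\omega)|\le\beta/\pi$. By \eqref{eq:Phi} and a telescoping sum,
\[
|\Phi(G(s))-\Phi(g(s))|_2\le J^2\Big(\sum_{k=0}^{q-2}2^{-k}\Big)|G(s)-g(s)|_2 .
\]
Equation \eqref{eq:SD} gives $\hat G-\hat g=\hat g\,\big(\widehat{\Phi(G)}-\widehat{\Phi(g)}\big)\,\hat G$. By Parseval's identity, in the norm of $L^2\big((0,\beta);L^2(\cM,\tau)\big)$,
\[
\|G-g\|_{L^2}\le(2-2^{2-q})\,\frac{\beta^2J^2}{\pi^2}\,\|G-g\|_{L^2}.
\]
For $\beta J\le\pi/\sqrt2$ this forces $G=g$. \qed

\subsection{All temperatures: proof of Theorem \ref{thm:all}}

\begin{lemma}\label{lem:mix}
For the multi-tetrahedral model, $\Phi(X,Y,1)=J^2\tau(X)\tau(Y)\,1$ for all $X,Y\in\cM$.
\end{lemma}
\begin{proof}
Let $\|X_a\|\le1$ for $a=1,2,3$. By \eqref{eq:multi},
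\[
\tau\big(X_1^{\top}\Phi(X_2,X_3,1)\big)=\frac{J^2}{6h}\sum_{t,t'}\mathrm{sgn}(t)\,\mathrm{sgn}(t')\,V_{tt'},
\qquad V_{tt'}=N^{-6}\av{\Delta^t,(1\otimes X_1\otimes X_2\otimes X_3)\Delta^{t'}} .
\]
The number $V_{tt'}$ is the contraction, along a tetrahedron, of the four tensors $N^{-3/2}1$ and $N^{-3/2}X_a$. Each has Euclidean norm at most $1$. The line between the identity and $X_a$ carries the pair of values $(p(t_a),p(t'_a))$.

Let $t\ne t'$, say $t_a\ne t'_a$. The four other points include three distinct ones, so their values determine $p$. Consider the flattening of $N^{-3/2}1$ that isolates line $a$. Its rows have disjoint supports and $N$ non-zero entries each, so its norm is $1/N$. Apply \eqref{eq:order}, starting with $X_a$ and then the identity. This gives $|V_{tt'}|\le1/N$. These terms contribute $O(h/N)$ in total.

Let $t=t'$. Let $E_a^t$ be the normalised partial trace over the index $p(t_a)$, seen as an orthogonal projection on matrices. Then $V_{tt}$ is a contraction of the $E^t_aX_a$ along a triangle. So $|V_{tt}|\le\prod_a|E^t_aX_a|_2$, and $V_{tt}=1$ when all $X_a=1$.

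The matrices have an orthonormal basis of Weyl operators. Each is a translation $p\mapsto p+r$ times a character $e^{2\pi i\xi(p)/N}$, with $\xi$ a linear form. The projection $E^t_a$ fixes this operator if
\[
r(t_a)=0\quad\text{and}\quad\xi\big((x-t_b)(x-t_c)\big)=0,
\]
and annihilates it otherwise. Fix one of the six orderings and let $\alpha$ vary. Both expressions are polynomials in $\alpha$ of degree at most two. The first vanishes identically only if $r=0$, and the second only if $\xi=0$. So each non-trivial Weyl operator survives for at most two values of $\alpha$.

For traceless $X$, the average of $|E_a^tX|_2^2$ over the $6h$ triples is thus at most $2|X|_2^2/h$. Split each $X_a$ into its trace and its traceless part. The average of $V_{tt}$ is then $\prod_a\tau(X_a)+O(h^{-1/2})$, and the lemma follows.
\end{proof}

We have $r_0=1$ and $r_1=0$. Suppose that $r_0,\dots,r_k$ are scalars. By the first expression in \eqref{eq:SigmaR} and Lemma \ref{lem:mix}, the coefficients of $\Sigma^R$ up to order $k$ are scalars. Then $r_{k+2}$ is a scalar, by \eqref{eq:volterra}. Hence all the moments of $\rho$ are scalars, and so are $\rho$ and $G$. By Lemma \ref{lem:scalar}, $G=g_\beta$ for every $\beta>0$. \qed

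\section{Further discussion}

Theorem \ref{thm:all} also determines the ground state energy $E_0$ of the multi-tetrahedral model. Since $f_n(\beta)\le-\beta E_0/n\le f_n(\beta)+\log2$, the ratio $E_0/n$ converges to the SYK value $-\lim_{\beta\to\infty}f_{\rm SYK}(\beta)/\beta$.

For the Gurau--Witten and Klebanov--Tarnopolsky models, we do not claim equality with the SYK free energy beyond $\beta J=\pi/\sqrt2$. Theorem \ref{thm:general} shows that any departure from it must come from a non-scalar solution of \eqref{eq:SD}. Their low temperature phases are therefore still melonic, and what remains open is a question about that equation.

Our statements concern the thermodynamics of the ungauged models. The propagator $G$ is built from the state of Proposition \ref{prop:pin}. We have not proved that the two-point function of the unperturbed Gibbs state converges, nor studied the $1/N$ corrections.

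\begin{thebibliography}{99}

\bibitem{BLM} A.~Biggs, L.~L.~Lin and J.~Maldacena, A melonic quantum mechanical model without disorder, arXiv:2601.08908.

\bibitem{CT} S.~Carrozza and A.~Tanasa, $O(N)$ random tensor models, Lett. Math. Phys. 106 (2016) 1531--1559, arXiv:1512.06718.

\bibitem{Del} T.~Delepouve, \emph{Quartic Tensor Models}, PhD thesis, Universit\'e Paris-Saclay (2017), arXiv:1706.07714.

\bibitem{DGR} T.~Delepouve, R.~Gurau and V.~Rivasseau, Universality and Borel summability of arbitrary quartic tensor models, Ann. Inst. H. Poincar\'e Probab. Statist. 52 (2016) 821--848, arXiv:1403.0170.

\bibitem{DLS} F.~J.~Dyson, E.~H.~Lieb and B.~Simon, Phase transitions in quantum spin systems with isotropic and nonisotropic interactions, J. Stat. Phys. 18 (1978) 335--383.

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, Commun. Math. Phys. 50 (1976) 79--95.

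\bibitem{Gal} T.~Gallai, Maximum-Minimum S\"atze und verallgemeinerte Faktoren von Graphen, Acta Math. Acad. Sci. Hungar. 12 (1961) 131--173.

\bibitem{GPSZ} D.~Gamarnik, F.~Pernice, A.~Schmidhuber and A.~Zlokapa, The free energy limit of the SYK model at high temperature, arXiv:2605.02768.

\bibitem{Gur10} R.~Gurau, The $1/N$ expansion of colored tensor models, Ann. Henri Poincar\'e 12 (2011) 829--847, arXiv:1011.2726.

\bibitem{Gur13} R.~Gurau, The $1/N$ expansion of tensor models beyond perturbation theory, Commun. Math. Phys. 330 (2014) 973--1019, arXiv:1304.2666.

\bibitem{Gur16} R.~Gurau, The complete $1/N$ expansion of a SYK-like tensor model, Nucl. Phys. B 916 (2017) 386--401, arXiv:1611.04032.

\bibitem{Har} A.~B.~Harris, Bounds for certain thermodynamic averages, J. Math. Phys. 8 (1967) 1044--1045.

\bibitem{HO} M.~B.~Hastings and R.~O'Donnell, Optimizing strongly interacting fermionic Hamiltonians, STOC 2022, arXiv:2110.10701.

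\bibitem{He} Y.~He, Free energy and spectral edge of the SYK model, arXiv:2607.18998.

\bibitem{KKTZ} J.~Kim, I.~R.~Klebanov, G.~Tarnopolsky and W.~Zhao, Symmetry breaking in coupled SYK or tensor models, Phys. Rev. X 9 (2019) 021043, arXiv:1902.02287.

\bibitem{Kit} A.~Kitaev, A simple model of quantum holography, talks at KITP (2015).

\bibitem{KMPT} I.~R.~Klebanov, A.~Milekhin, F.~Popov and G.~Tarnopolsky, Spectra of eigenstates in fermionic tensor quantum mechanics, Phys. Rev. D 97 (2018) 106023, arXiv:1802.10263.

\bibitem{KT} I.~R.~Klebanov and G.~Tarnopolsky, Uncolored random tensors, melon diagrams, and the Sachdev--Ye--Kitaev models, Phys. Rev. D 95 (2017) 046004, arXiv:1611.08915.

\bibitem{LEC} A.~Lempel, S.~Even and I.~Cederbaum, An algorithm for planarity testing of graphs, in \emph{Theory of Graphs (Rome, 1966)}, Gordon and Breach (1967) 215--232.

\bibitem{Lieb} E.~H.~Lieb, Flux phase of the half-filled band, Phys. Rev. Lett. 73 (1994) 2158--2161.

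\bibitem{Mon} A.~Montanari, Estimating random variables from random sparse observations, Eur. Trans. Telecommun. 19 (2008) 385--403.

\bibitem{Pra} S.~Prakash, Deterministic hypergraph SYK: melonic dominance and maximal chaos without disorder averaging, arXiv:2609.19255.

\bibitem{SY} S.~Sachdev and J.~Ye, Gapless spin-fluid ground state in a random quantum Heisenberg magnet, Phys. Rev. Lett. 70 (1993) 3339, arXiv:cond-mat/9212030.

\bibitem{Sew} G.~L.~Sewell, KMS conditions and local thermodynamical stability of quantum lattice systems II, Commun. Math. Phys. 55 (1977) 53--61.

\bibitem{Wit} E.~Witten, An SYK-like model without disorder, J. Phys. A 52 (2019) 474002, arXiv:1610.09758.

\end{thebibliography}
\end{document}
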